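\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sE}{\mathsf E}
\newcommand{\sN}{\mathsf N}

\begin{document}

\title{\bf Fast Arnold diffusion in the planetary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We study $n\ge2$ planets, with masses of order $\mu$, moving in space on nearly circular and nearly coplanar orbits. For a dense set of semi-major axes and almost all mass ratios, we prove that the actions of the Laplace--Lagrange modes can be redistributed in any way compatible with the angular momentum and the secular energy. The size of the drift does not depend on $\mu$. It takes a time of order $1/\mu$, which is optimal. The proof rests on a shadowing theorem for three time scale systems that needs neither isochrony nor invariant tori.

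\section{Introduction}

Berti and Bolle \cite{BB} showed that, in a Hamiltonian system with three time scales, the actions conjugate to the slow angles can drift in polynomial time although the splitting determinant is exponentially small. Their model is isochronous, with a very small coupling, and they presented it as a step towards more general systems. Here we establish fast diffusion in the planetary problem, where Arnold \cite{A2} expected his instability to occur. We do so in the regime of his stability theorem \cite{A1}: small masses, small eccentricities and small inclinations.

Consider a star of mass $1$ and $n\ge2$ planets of masses $\mu m_1,\dots,\mu m_n$. In terms of the heliocentric positions $r_j\in\R^3$ and the barycentric momenta $\mu P_j$, the Hamiltonian is
\begin{equation}\label{H}
\mathcal H_\mu=\sum_j\Big(\frac{|P_j|^2}{2m_j}-\frac{m_j}{|r_j|}\Big)
+\mu\Big(\frac12\Big|\sum_jP_j\Big|^2-\sum_{j<l}\frac{m_jm_l}{|r_j-r_l|}\Big).
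\end{equation}
For $\mu=0$ the planets describe ellipses, with distinct semi-major axes $a_1,\dots,a_n$. For small $\mu$, and eccentricities and inclinations of a small size $\rho$, the theory of Laplace and Lagrange describes the slow deformation of these ellipses as a superposition of $d=2n-1$ oscillations. We denote their frequencies by $\mu\sigma_1,\dots,\mu\sigma_d$ and their actions by $\cI_1,\dots,\cI_d$. The actions are of order $\rho^2$, and in that theory they are constant. The problem of {\it Arnold diffusion} is whether some true motions change them by an amount of order $\rho^2$, however small $\mu$ is.

Suppose that two of the planets, labelled $1$ and $2$, are in a mean motion resonance:
\begin{equation}\label{res}
(a_2/a_1)^{3/2}=p/q,\qquad p>q\ge3\ \hbox{ odd and coprime},\qquad k:=p-q\ge4 .
\end{equation}
Such ratios are dense in $(1,\infty)$. The other planets may be anywhere. There are then three time scales: the revolutions, with frequencies of order $1$; the resonant pendulum, with frequency $(\mu\rho^k)^{1/2}$; and the precessions, with frequencies of order $\mu$.

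Our main result is {\it theorem \ref{main}}. It holds for almost all semi-major axes satisfying (\ref{res}) and almost all $m=(m_1,\dots,m_n)$. Prescribe finitely many points of a polytope
\[
\Big\{\cI\in[0,\infty)^d\ :\ \sum_j\cI_j=c_1\rho^2,\quad \sum_j\sigma_j\cI_j=c_2\rho^2\Big\}.
\]
Then, for $\rho$ small and all $\mu\le\mu_0(\rho)$, a motion visits these points in the given order, up to an error that is small with respect to $\rho^2$, within the time
\begin{equation}\label{Td}
T_d\le \frac{C}{\mu\,\rho^{k-2}} .
\end{equation}
The two constraints come from the conservation of angular momentum and energy. The bound (\ref{Td}) is optimal in both $\mu$ and $\rho$. The result is of interest already for three bodies, where the polytope is a segment: two almost coplanar planets can acquire a mutual inclination comparable with their initial eccentricities. We do not estimate $\mu_0(\rho)$ or the measure of the drifting motions. The semi-major axes do not drift along our orbits.

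In this region of phase space the known results mostly concern stability. There is a set of positive measure of quasi-periodic motions \cite{A1,F,CP1}. The semi-major axes are stable for exponentially long times \cite{Ni}. Away from mean motion resonances, the secular actions are stable for times $\mu^{-1}\rho^{-N}$ with $N$ large \cite{CP2}. Theorem \ref{main} shows that at the resonances (\ref{res}) this last property fails for $N>k-2$.

The closest instability results are those of Clarke, Fejoz and Guardia \cite{CFG1,CFG2}. They prove Arnold diffusion, with polynomial time estimates, for four or more bodies with widely separated semi-major axes and a large mutual inclination. For the restricted three-body problem, drift along mean motion resonances is obtained in \cite{FGKR,GKMR} under hypotheses that are checked numerically, and near-parabolic motions are treated in \cite{GPS}. A computer-assisted proof for a planar three-body problem with one very small mass is given in \cite{CaG}. To our knowledge, Arnold diffusion had not been proved in the nearly circular and nearly coplanar regime, nor in polynomial time for two planets.

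In the works on three time scale systems \cite{CG,GGM,BB,Pr}, the drifting orbit follows a chain of whiskered tori, and each transition contains a single swing of the pendulum. We proceed differently, for the following three reasons. Let $\delta$ be the ratio between the slow frequencies and that of the pendulum.

$(i)$ The area of the separatrix varies with the slow variables. An orbit that leaves the saddle therefore makes about $1/\delta$ swings before it comes back. During such an {\it excursion} the actions $\rho^{-2}\cI$ change by an amount of order $\kappa=\rho^{k-2}$, which is independent of $\mu$.

$(ii)$ By waiting near the saddle, the orbit can choose when to leave. We show that this gives progress in every direction of the polytope. The argument uses only the signs of two coefficients of the disturbing function, together with some algebra on the Laplace--Lagrange matrices.

$(iii)$ The number of swings depends on the departure time. By continuity, some orbits come back so close to the stable manifold that they can wait again for as long as we wish.

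The adiabatic description of the motion across a separatrix, including the formula for the change of energy in one swing, is due to Neishtadt and others \cite{N,AKN}. Wisdom \cite{W} used it to explain chaos at a mean motion resonance. Orbits of slow--fast systems that shadow concatenations of averaged trajectories were constructed, in other settings, in \cite{BG,Bo}. Orbits with many swings appear in \cite{KK}, and our shooting argument is of Wa\.zewski's type, as in \cite{HM}.

Section 2 reduces (\ref{H}) to a slow--fast system and defines the excursions. Section 3 states a splitting condition, verifies it for (\ref{H}), and derives from it chains of excursions that go in any prescribed direction. Section 4 proves that these chains are shadowed by true orbits. The letters $C$ and $c$ stand for positive constants which do not depend on $\mu$ or $\delta$.

\section{Preliminaries}

Let $\Lambda_j=m_j\sqrt{a_j}$ and let $\lambda_j$ be the mean longitude of planet $j$. Let $e_j\in\C$ have the eccentricity as modulus and the longitude of the perihelion as argument. Define $\iota_j\in\C$ in the same way from the inclination and the node. The Poincar\'e variables consist of $(\Lambda,\lambda)$ and of $2n$ complex secular variables. Up to cubic terms, the latter equal $\sqrt{\Lambda_j/2}\,e_j$ and $\sqrt{\Lambda_j/2}\,\iota_j$. We write
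\[
\mathcal H_\mu=H_0(\Lambda)-\mu\cR,\qquad H_0=-\sum_j\frac{m_j^3}{2\Lambda_j^2}.
\]
From now on a dot denotes the derivative with respect to the slow time $s=\mu t$.

The quadratic part of the average of $\cR$ over $\lambda$ generates the Laplace--Lagrange equations \cite[Ch.~7]{MD}
\begin{equation}\label{LL}
\dot e_j=i\sum_{l\ne j}m_l(\alpha_{jl}e_j-\beta_{jl}e_l),\qquad
\dot\iota_j=-i\sum_{l\ne j}m_l\alpha_{jl}(\iota_j-\iota_l).
\end{equation}
Here $\alpha_{jl}$ and $\beta_{jl}$ equal $a_<\,b^{(r)}_{3/2}(a_</a_>)/(4\sqrt{a_j}\,a_>^2)$ with $r=1$ and $r=2$ respectively, where $a_<$ and $a_>$ are the smaller and the larger of $a_j,a_l$. We use the following properties of these Laplace coefficients. One has $0<\beta_{jl}<\alpha_{jl}$, and $\beta_{jl}/\alpha_{jl}$ is symmetric in $j,l$. The function $\alpha_{jl}$ is analytic for $a_j\neq a_l$ and tends to infinity as $a_j/a_l\to1$.

We write (\ref{LL}) as $\dot e=i\sE(m)e$, $\dot\iota=i\sN(m)\iota$. The matrix $\sN$ has a simple eigenvalue $0$, which corresponds to a tilt of the whole system. Fix reference values $a$, $\Lambda^0$. Let $\sigma_1,\dots,\sigma_d$ be the eigenvalues of $\sE$ and the nonzero eigenvalues of $\sN$. The corresponding normal coordinates are obtained from Poincar\'e's secular variables by a real orthogonal matrix. The actions $\cI_j$ are their squared moduli.

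We restrict ourselves to motions with vertical angular momentum. By \cite{CP1,CP2}, this invariant manifold carries analytic symplectic coordinates $(\Lambda,\lambda,\zeta)$, with $\zeta\in\C^d$ near $0$, which have the following properties.
\begin{itemize}
\item $\Lambda$ is unchanged, and $\lambda$ is shifted by a function of $(\Lambda,\zeta)$ that vanishes at $\zeta=0$.
\item After a constant linear change, $\zeta$ agrees at $\Lambda=\Lambda^0$ with the normal coordinates, up to cubic terms.
\item Rotations about the vertical axis act by $\lambda_j\mapsto\lambda_j+g$, $\zeta\mapsto e^{ig}\zeta$.
\end{itemize}
For a function $F$ of $\zeta_j=\sqrt{J_j}\,e^{i\theta_j}$ we denote by $X_F$ the Hamiltonian vector field $\dot\theta=\partial_JF$, $\dot J=-\partial_\theta F$.

We shall deal with systems of the form
\begin{equation}\label{SF}
\begin{gathered}
\delta\dot x=\partial_Yh_\delta+o(\delta),\qquad
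\delta\dot Y=-\partial_xh_\delta+o(\delta),\qquad
\dot z=X_V(x,z)+o(1),\\
h_\delta(x,Y,z)\longrightarrow \tfrac12Y^2+V(x,z)\quad\hbox{in }C^4\hbox{ as }\delta\to0 .
\end{gathered}
\end{equation}
Here $x\in\T=\R/2\pi\Z$, $z$ varies in an open subset of a symplectic space, $V$ is real-analytic, and $X_V$ is computed at frozen $x$. The remainders may depend on further variables, such as fast angles. We require only that solutions depend continuously on their initial data, that $(x,Y,z)$ can be prescribed at $s=0$, and that the estimates are uniform for bounded $s$ and for $(Y,z)$ in compact sets.

Let $\omega=\partial H_0(\Lambda^0)$, $l^0=(q,-p,0,\dots,0)$ and $x=l^0\cdot\lambda$. By (\ref{res}), $l^0\cdot\omega=0$. For almost every $a$ satisfying (\ref{res}) there are $\gamma_0,\tau>0$ such that
\begin{equation}\label{dio}
|l\cdot\omega|\ge\gamma_0|l|^{-\tau}\qquad\forall\, l\in\Z^n\setminus\Z l^0 .
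\end{equation}

\begin{lemma}\label{nf}
Assume (\ref{dio}). Let $V(x,\zeta)$ be the average of $\cR(\Lambda^0,\cdot,\zeta)$ over the level sets of $x$. In any region $|\Lambda-\Lambda^0|\le R\sqrt\mu$ there is a symplectic change of variables, $O(\mu)$-close to the identity, after which the solutions starting on the line $\Lambda=\Lambda^0-\delta Y l^0$ obey (\ref{SF}) with $z=\zeta$. Here $\delta$ is a constant multiple of $\sqrt\mu$.
\end{lemma}

\begin{proof}
Give weight $1$ to $\Lambda-\Lambda^0$ and weight $2$ to $\mu$. By (\ref{dio}), the operator $\omega\cdot\partial_\lambda$ can be inverted on smooth functions with zero average over the level sets of $x$. We perform finitely many averaging steps, with generating functions that are divisible by $\mu$ and polynomial in $(\Lambda-\Lambda^0,\mu)$. Each step raises the weight of the non-resonant terms. We obtain
\begin{equation}\label{nform}
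H_0(\Lambda)-\mu N(\Lambda,x,\zeta,\mu)+O(\mu^3),
\end{equation}
where $N$ is smooth, $N(\Lambda^0,x,\zeta,0)=V$, and the remainder is estimated in $C^1$.

For bounded $s$, $\Lambda$ therefore stays within $O(\mu^2)$ of the line $\Lambda^0+yl^0$. On this line $y$ is conjugate to $x$, and $H_0=H_0(\Lambda^0)-c_0y^2/2+O(y^3)$ with $c_0>0$. It remains to set $\delta=\sqrt{\mu/c_0}$, $y=-\delta Y$ and $h_\delta=N-(H_0(\Lambda)-H_0(\Lambda^0))/\mu$.
\end{proof}

We now describe the limit of (\ref{SF}) as $\delta\to0$. Let $\cD$ be the open set of those $z$ for which $V(\cdot,z)$ has exactly two critical points, both nondegenerate. Define
\[
K(z)=\max_xV(x,z),\qquad
\cA(E,z)=\int_\T\big(2(E-V(x,z))\big)_+^{1/2}dx,\qquad T=\partial_E\cA ,
\]
\[
S(z)=\cA(K(z),z),\qquad \Theta=dS(X_K)\quad\hbox{on }\cD .
\]
Thus $S$ is the area under the upper separatrix of the frozen pendulum $Y^2/2+V$. We shall see that $\delta\Theta$ measures the splitting of this separatrix.

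A solution that stays near the saddle follows $X_K$. Pieces of orbits of $X_K$ in $\cD$ will be called {\it waiting arcs}.

The frozen pendulum with energy $E$ {\it rotates} if $E>K(z)$. It {\it librates} if $z\in\cD$ and $\min_x V<E<K(z)$. In both cases $T$ is the duration of a {\it swing}, by which we mean a full rotation or half a libration. The time average of $X_V$ along the frozen orbit is
\[
\overline X_E=-X_{\cA(E,\cdot)}/T .
\]
This vector field preserves $\cA(E,\cdot)$.

\begin{definition}
An {\it excursion} is a continuous curve $z(s)$, $s_-\le s\le s_+$, which solves $\dot z=\overline X_E(z)$ with $K(z)\ne E$ for $s_-<s<s_+$, and whose end points lie in $\cD$ and satisfy $K=E$ and $\Theta\ne0$. We set
\[
\cN=\int_{s_-}^{s_+}\frac{ds}{T(E,z(s))}.
\]
\end{definition}

\begin{lemma}\label{exc}
Let $z_-\in\cD$, $\Theta(z_-)\neq0$ and $E=K(z_-)$. Exactly one solution of $\dot z=\overline X_E(z)$ issues from $z_-$ and has $K\ne E$ for small positive times. Along it, $E-K$ has the sign of $-\Theta(z_-)$. Excursions persist when their starting point is moved slightly, and they depend continuously on it, together with $s_+-s_-$ and $\cN$.
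\end{lemma}

\begin{proof}
Put $\tilde\cA(w,z)=\cA(K(z)+w,z)$. On each side of $w=0$ one has the classical expansion
\[
\tilde\cA=f_1(w,z)\,w\log|w|+f_2(w,z),
\]
with $f_1,f_2$ analytic up to $w=0$, $f_1(0,z)<0$ and $f_2(0,z)=S(z)$. It follows from the normal form near the saddle.

Let $w=E-K(z)$, and let $X_{\tilde\cA}$ and $d\tilde\cA$ be computed at frozen $w$. Then $\overline X_E=X_K-X_{\tilde\cA}/T$ and $T\dot w=-d\tilde\cA(X_K)$. The last quantity tends to $-\Theta$ as $w\to0$. So near either end we may use $w$ as the independent variable:
\[
\frac{dz}{dw}=\frac{X_{\tilde\cA}-TX_K}{d\tilde\cA(X_K)},\qquad
\frac{ds}{dw}=-\frac{T}{d\tilde\cA(X_K)} .
\]
The right-hand sides and their $z$-derivatives are $O(|\log|w||)$, which is integrable. Gronwall's lemma gives existence, uniqueness and continuous dependence up to $w=0$. Away from $w=0$ the equation is smooth.
\end{proof}

\begin{definition}
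An excursion is {\it twisting} if $\cN$ is not locally constant when the starting point is moved along its $X_K$-orbit. A {\it chain} is a continuous curve $z(s)$ made of finitely many waiting arcs, of positive duration, separated by twisting excursions.
\end{definition}

Along a chain, $K$ has the same value on all the waiting arcs.

\section{The splitting condition}

We now consider families of real-analytic potentials
\begin{equation}\label{Vk}
V_\kappa=B_\kappa(J)+\kappa\,U_\kappa(x,\theta,J),\qquad z=(\theta,J)\in\T^d\times\cO ,
\end{equation}
where $\cO\subset\R^d$ is open and convex. We assume that, as $\kappa\to0$,
\[
B_\kappa\to\sigma\cdot J,\qquad
U_\kappa\to A_0(\theta,J)+{\rm Re}\big(A(\theta,J)e^{ix}\big)
\]
in $C^3$ on compact sets, with $A_0$ and $A$ real-analytic. We set $b=|A|$.

We allow for symmetries. Let $G\subsetneq\R^d$ be a rational subspace such that, for $g\in G$, the shift $\theta\mapsto\theta+g$ only translates $V_\kappa$ in the variable $x$. Then $K$, $\cA$, $A_0$ and $b$ are invariant under $G$. In particular $g\cdot J$ is constant along chains. The directions in which $J$ may drift form the space
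\[
\mathcal E=(G+\R\sigma)^\perp .
\]
By a {\it line} we mean a curve $s\mapsto\theta_0+\sigma s$ in $\T^d$.

\begin{condition}[{\bf Splitting condition}]\label{cond}
One has
\begin{itemize}
\item[$(i)$] $\sigma\cdot l\ne0$ for all nonzero $l\in\Z^d\cap G^\perp$.
\end{itemize}
Moreover, for every $J\in\cO$:
\begin{itemize}
\item[$(ii)$] some line contains no zero of $A(\cdot,J)$;
\item[$(iii)$] if $\xi\cdot\partial_\theta\, b^2(\cdot,J)$ vanishes identically, then $\xi\in G$.
\end{itemize}
\end{condition}

We first verify this condition for the planetary problem. We begin with a property of the matrices $\sE$ and $\sN$.

\begin{lemma}\label{alg}
The following holds for almost every $a$ satisfying (\ref{res}). Let $Q(v_1,v_2)$ be a homogeneous polynomial with $Q(0,1)\ne0$. Then for almost every $m\in(0,\infty)^n$:
\begin{itemize}
\item[$(a)$] $\sigma\cdot l\ne0$ for every nonzero $l\in\Z^d$ with $\sum l_j=0$;
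\item[$(b)$] $Q(v_1,v_2)\ne0$ for every eigenvector $v$ of $\sE$;
\item[$(c)$] $v_1\ne v_2$ for every eigenvector $v$ of $\sN$ with nonzero eigenvalue.
\end{itemize}
\end{lemma}

\begin{proof}
We require of $a$ that $\alpha_{21},\dots,\alpha_{n1}$ be rationally independent, and that $\alpha_{1j}\ne\alpha_{2j}$ for $j\ge3$. This excludes a null set. Indeed, on each interval where they are analytic in $a_j$, $j\ge3$, the functions $\alpha_{j1}$ and $\alpha_{1j}-\alpha_{2j}$ are unbounded.

The matrices $\sE(m)$, $\sN(m)$ are linear in $m$, and we let $m$ vary in $\C^n$. At $m^*=(1,0,\dots,0)$ their eigenvalues are $0,\alpha_{21},\dots,\alpha_{n1}$ and $0,-\alpha_{21},\dots,-\alpha_{n1}$. For $j\ge2$, the eigenvector of $\pm\alpha_{j1}$ is the $j$-th coordinate vector. The eigenvalues are simple, so near $m^*$ they continue as analytic functions $g_1,\dots,g_n$ and $0,s_2,\dots,s_n$.

Let $\Pi_j$ be the plane where only $m_1$ and $m_j$ are nonzero. On $\Pi_j$ all these functions are linear, except for $g_1$ and $g_j$. These two are the roots of a quadratic polynomial with discriminant
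\[
(u_1-u_2)^2+4(\beta_{1j}/\alpha_{1j})^2u_1u_2,\qquad u_1=m_j\alpha_{1j},\quad u_2=m_1\alpha_{j1}.
\]
Since $0<\beta_{1j}<\alpha_{1j}$, this is not a square. Hence $g_1$ and $g_j$ are conjugate irrational functions on $\Pi_j$.

$(a)$ Suppose that $\sum l_jg_j+\sum l_j's_j\equiv0$ near $m^*$, with integer coefficients. Restricting to $\Pi_j$ gives $l_j=l_1$. Since ${\rm tr}\,\sE+{\rm tr}\,\sN=0$ (Herman's resonance, see \cite{F}), we get $\sum(l_j'-l_1)s_j\equiv0$. Evaluating at $m^*$ gives $l_j'=l_1$. So all the coefficients are equal, and they vanish if their sum does.

Now fix a nonzero integer vector with zero sum. Take the product of the corresponding combinations over all permutations of the $g_j$ and of the $s_j$. It is a polynomial in $m$, and we have just seen that it is not zero. Countably many such polynomials have to be avoided, which proves $(a)$.

$(b)$ The polynomial $\chi(\nu,m)=\det(\nu-\sE(m))$ is irreducible, because a factor that has the root $g_1$ also has the root $g_j$, by restriction to $\Pi_j$. Let $u=(0,1,\dots,1)$ and $v(\nu,m)={\rm adj}(\nu-\sE(m))u$. When $\nu$ is an eigenvalue, $v$ is an eigenvector or zero. At $(\nu,m)=(\alpha_{21},m^*)$ it is a nonzero multiple of the second coordinate vector. So $\chi$ does not divide $Q(v_1,v_2)$, and their resultant in $\nu$ is a nonzero polynomial in $m$. The eigenvalues being simple by $(a)$, this proves $(b)$.

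$(c)$ Define $v(\nu,m)$ in the same way from $\sN$. It suffices to show that, for each $j$, the function $v_1-v_2$ evaluated at $\nu=s_j(m)$ is not identically zero; the product over $j$ is then a nonzero polynomial in $m$. For $j=2$, evaluate at $m^*$. For $j\ge3$, take $m\in\Pi_j$ near $m^*$ with $m_j\ne0$, so that $v_j\ne v_1$. If $v_1=v_2$, the first two rows of $\sN v=s_jv$ read
\[
s_jv_1=m_j\alpha_{1j}(v_j-v_1),\qquad s_jv_1=m_j\alpha_{2j}(v_j-v_1).
\]
This contradicts $\alpha_{1j}\ne\alpha_{2j}$.
\end{proof}

\begin{lemma}\label{planet}
For almost every $a$ satisfying (\ref{res}), and then for almost every $m$, there is a symplectic change of the variable $\zeta$, equal to the identity up to cubic terms, with the following property. In the coordinates $\zeta_j=\rho\sqrt{J_j}\,e^{i\theta_j}$, the potential of lemma \ref{nf} becomes
\[
V={\rm const}+\rho^2V_\kappa,\qquad\kappa=\rho^{k-2},
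\]
where $V_\kappa$ has the form (\ref{Vk}) with $\cO=(0,\infty)^d$ and $G=\R(1,\dots,1)$. Moreover $V_\kappa$ satisfies condition \ref{cond}.
\end{lemma}

\begin{proof}
By rotation invariance, $V(x-kg,e^{ig}\zeta)=V(x,\zeta)$. So the coefficient of $e^{ijx}$ in $V$ contains only monomials $\zeta^\alpha\bar\zeta^\beta$ with $|\alpha|-|\beta|=jk$. Therefore
\[
V=V_0(\zeta)+{\rm Re}\big(A(\zeta)e^{ix}\big)+O(|\zeta|^{k+2}),
\]
where $V_0={\rm const}+\sum\sigma_j|\zeta_j|^2+O(|\zeta|^4)$ and $A$ is a homogeneous polynomial of degree $k$ in $\zeta$ alone.

Property $(i)$ is lemma \ref{alg}$(a)$. It allows us to put $V_0$ in Birkhoff normal form up to $O(|\zeta|^{k+2})$, by a transformation that commutes with the rotations. This leaves $A$ unchanged and gives (\ref{Vk}), with $A_0=0$.

We claim that {\it $A$ contains each of the pure powers $\zeta_1^k,\dots,\zeta_d^k$}. Up to a factor $2m_1m_2$, $A$ is the leading term of the coefficient of $e^{i(q\lambda_1-p\lambda_2)}$ in $|r_1-r_2|^{-1}-P_1\cdot P_2/(m_1m_2)$. As a polynomial in $e_1,e_2,\iota_1,\iota_2$, this term does not depend on $m$. When $e_1=0$, $P_1$ contains only the harmonics $e^{\pm i\lambda_1}$, so $P_1\cdot P_2$ does not contribute. We compute two coefficients.

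First let $\iota=0$, and call $Q(e_1,e_2)$ the resulting polynomial. Take $e_1=0$ and expand $|r_1-r_2|^{-1}$ in Legendre polynomials. The coefficient $c_{l}$ of $e^{iq\psi}$ in the $l$-th Legendre polynomial of $\cos\psi$ is positive if $l-q$ is even and nonnegative, and zero otherwise. We then need the $p$-th Fourier coefficient, in the mean anomaly, of $(|r_2|/a_2)^{-l-1}e^{iq f}$, where $f$ is the true anomaly. Integrating with respect to the eccentric anomaly, one finds that its leading term is $(|e_2|/2)^k$ times the coefficient $\gamma_l$ of $u^k$ in
\[
(1-u)^{-l-q}e^{pu}.
\]
Clearly $\gamma_l>0$. Hence $Q(0,1)=2^{-k}\sum_lc_l\gamma_la_1^la_2^{-l-1}>0$.

Next let $e=0$. The angle $\psi$ between $r_1$ and $r_2$ satisfies
\[
\cos\psi=\cos(\lambda_1-\lambda_2)
+\tfrac14{\rm Re}\big((\iota_1-\iota_2)^2e^{-i(\lambda_1+\lambda_2)}\big)+\dots
\]
The omitted terms either are quadratic in $\iota$ and depend on $\lambda$ only through $\lambda_1-\lambda_2$, or are of higher order. We have
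\[
q\lambda_1-p\lambda_2=-\tfrac k2(\lambda_1+\lambda_2)+\tfrac{p+q}2(\lambda_1-\lambda_2),
\]
and $k/2$, $(p+q)/2$ are integers. Expand $(a_1^2+a_2^2-2a_1a_2\cos\psi)^{-1/2}$ to order $k/2$ in the second term of $\cos\psi$. The leading term of the required coefficient is then a positive multiple of
\[
b_{(k+1)/2}^{((p+q)/2)}(a_1/a_2)\,(\iota_1-\iota_2)^k ,
\]
and this Laplace coefficient is positive.

The coefficient of $\zeta_j^k$ in $A$ is thus a nonzero multiple of $Q(v_1,v_2)$ or of $(v_1-v_2)^k$, where $v$ is the eigenvector of the $j$-th mode. The claim follows from lemma \ref{alg}$(b)$ and $(c)$.

Fix $J$. For $j\neq l$, the harmonic $e^{ik(\theta_j-\theta_l)}$ of $|A|^2$ comes only from the product of $\zeta_j^k$ with $\bar\zeta_l^k$. Its coefficient is therefore nonzero, which proves $(iii)$.

On the torus $|\zeta_j|^2=J_j$ the conjugate of $A$ equals $A^*(\zeta)=\bar A(J_1/\zeta_1,\dots,J_d/\zeta_d)$. Suppose that the zero set of $A$ on this torus has dimension $d-1$. The torus is totally real, so $A$ and $A^*$ have a common factor that is not a monomial. Every nonconstant factor of $A$ is homogeneous and contains all the pure powers. Its Newton polytope is thus a positive multiple of the standard simplex. For a factor of $A^*$ it is, up to translation, a negative multiple. These cannot agree, since $d\ge3$ and a simplex of dimension at least $2$ is not centrally symmetric. So the zero set has dimension at most $d-2$, and almost every line avoids it. This proves $(ii)$.
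\end{proof}

We return to the general family (\ref{Vk}) and assume condition \ref{cond} for the rest of this section. We first study the chains in the limit $\kappa=0$. Fix $J$, and write $b(s)$ for the value of $b$ along a line. By $(i)$, every line is equidistributed modulo $G$ and returns to every $G$-invariant open set with bounded gaps.

For $\ell>0$ define $\Phi_\ell(b)$ by
\[
\int_\T\big(2(\Phi_\ell(b)-b\cos x)\big)_+^{1/2}dx=8\sqrt\ell .
\]
This is the energy of the orbit of the pendulum $Y^2/2+b\cos x$ whose action equals that of the separatrix for $b=\ell$. We have $\Phi_\ell(\ell)=\ell$. For $b\ne\ell$, the derivative $\Phi_\ell'(b)$ is the time average of $\cos x$ on that orbit. Hence
\begin{equation}\label{Phi}
\Phi_\ell'(b)<1\quad(b\ne\ell),\qquad \Phi_\ell'(b)\to1\quad(b\to\ell).
\end{equation}
Near $b=0$, $\Phi_\ell$ is a smooth function of $b^2$.

An {\it $\ell$-interval} on a line is a bounded component of $\{s: b(s)\ne\ell\}$ at whose ends $\dot b\ne0$. It is of {\it libration type} if $b>\ell$ on it, and of {\it rotation type} otherwise. A {\it plan} on $[0,s_f]$ is a finite family of such intervals, possibly with different levels, whose closures are disjoint and contained in $(0,s_f)$, and outside of which $b>0$. Its {\it displacement} is
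\[
\Delta=-\int_0^{s_f}\partial_\theta\big(A_0+\Psi_s(b)\big)\,ds,
\]
where $\Psi_s=\Phi_\ell$ on each $\ell$-interval of the plan and $\Psi_s(b)=b$ elsewhere. Adding to a plan an $\ell$-interval $I$ on which $b>0$ changes $\xi\cdot\Delta$ by
\[
g(I)=\int_I\big(1-\Phi_\ell'(b)\big)\,\xi\cdot\partial_\theta b\ ds .
\]

\begin{lemma}\label{gain}
Let $\xi\notin G+\R\sigma$. On some line there is an $\ell$-interval $I$, with $b>0$ on its closure, such that $g(I)\ne0$.
\end{lemma}

\begin{proof}
Suppose not, and take a line given by $(ii)$. By $(iii)$, $b$ is not constant on $\T^d$. So $b(s)$ is a nonconstant analytic function, and its maximal intervals of monotonicity $I_j$, $j\in\Z$, are bounded.

On the interior of $I_j$, write the quotient $\xi\cdot\partial_\theta b/\dot b$ as a function $R_j$ of the value $\beta=b(s)$. Near every point $\beta_0$ of its domain, $R_j$ is a meromorphic function of an odd root of $\beta-\beta_0$. Two functions of this kind that agree on an open interval agree on the whole interval where both are defined.

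Let $\beta_0$ be the extremal value of $b$ between $I_j$ and $I_{j+1}$. For $\ell$ close to $\beta_0$, on the appropriate side, there is a short $\ell$-interval $I$ around this extremum, and
\[
g(I)=\int_\ell^{\beta_0}\big(1-\Phi_\ell'(\beta)\big)\big(R_j(\beta)-R_{j+1}(\beta)\big)\,d\beta .
\]
Near $\beta_0$, the difference $R_j-R_{j+1}$ is a convergent Laurent series in a root of $|\beta-\beta_0|$. So it has a constant sign there, or vanishes identically. Since $g(I)=0$, (\ref{Phi}) shows that it vanishes. By induction on $|j|$, all the $R_j$ are restrictions of a single function $R$.

Choose an open interval $\mathcal U$ on which $R$ is analytic. The line is dense modulo $G$, so
\[
\big(\xi-R(b)\,\sigma\big)\cdot\partial_\theta b=0\qquad\hbox{on }b^{-1}(\mathcal U)\subset\T^d .
\]
Suppose that $R$ is constant on $\mathcal U$. Then $(\xi-R\sigma)\cdot\partial_\theta b^2$ vanishes identically, by analyticity. By $(iii)$, $\xi\in G+\R\sigma$, contrary to our assumption.

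Suppose that $R$ is not constant. By $(i)$ we can choose $\beta\in\mathcal U$ such that $(\xi-R(\beta)\sigma)\cdot l\ne0$ for all nonzero $l\in\Z^d\cap G^\perp$. The nonempty closed set $\{b=\beta\}$ is then invariant under $G$ and under a linear flow that is minimal modulo $G$. So it is the whole torus, which is again a contradiction.
\end{proof}

\begin{lemma}\label{plan}
Let $\xi\notin G+\R\sigma$ and $0<b_*<\max_\theta b$. On every line with $b(0)\ge b_*$ there is a plan with $\xi\cdot\Delta\ge2$ and $b(s_f)>b_*$.
\end{lemma}

\begin{proof}
Let $I^*$ be given by lemma \ref{gain}. The function $b(s)$ has only countably many critical values on our line. Choose a noncritical level $\ell$ close to the level of $I^*$. Choose a noncritical level $\ell_0>0$ smaller than $\ell$, than $b_*$, and than half the minimum of $b$ on $I^*$. The components of $\{b\ne\ell\}$ and of $\{b<\ell_0\}$ have bounded lengths.

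Take $s_f$ large, with $b(s_f)>b_*$. Let $\mathcal F$ be the family of $\ell$-intervals of the same type as $I^*$ whose closure lies in $(0,s_f)$. To each $\mathcal S\subset\mathcal F$ we associate a plan. It consists of $\mathcal S$ and of those components of $\{b<\ell_0\}$ in $(0,s_f)$ that are not contained in a member of $\mathcal S$. Its displacement satisfies
\[
\xi\cdot\Delta(\mathcal S)=\xi\cdot\Delta(\emptyset)+\sum_{I\in\mathcal S}g_I ,
\]
with numbers $g_I$ that do not depend on $\mathcal S$. If $b>\ell_0$ on $I$, then $g_I=g(I)$.

For $\mathcal S=\emptyset$ and for $\mathcal S=\mathcal F$, the function $\Psi_s$ does not depend on $s$, except near the two ends of $[0,s_f]$. Up to a bounded error, $\Delta(\mathcal S)$ is then the integral along the line of the gradient of a single $G$-invariant function on $\T^d$. This function is $C^1$, by (\ref{Phi}). Equidistribution gives $\Delta(\mathcal S)=o(s_f)$ in both cases, and so $\sum_{\mathcal F}g_I=o(s_f)$.

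On the other hand, the line passes close to the starting point of $I^*$, modulo $G$, with bounded gaps. Each passage produces a member of $\mathcal F$ with $|g_I|\ge|g(I^*)|/2$. Hence $\sum_{\mathcal F}|g_I|\ge cs_f$. For $\mathcal S=\{I:g_I>0\}$ we obtain $\xi\cdot\Delta(\mathcal S)\ge cs_f/2-o(s_f)$.
\end{proof}

\begin{lemma}\label{chain}
Let $J^0,\dots,J^M\in\cO$ satisfy $J^j-J^0\in\mathcal E$, and let $\eta>0$. There is $C$ such that, for all small $\kappa$, $V_\kappa$ has a chain of duration at most $C/\kappa$ which starts with $J=J^0$ and along which $J$ passes within $\eta$ of $J^1,\dots,J^M$, in this order.
\end{lemma}

\begin{proof}
Let $\mathcal Q\subset\cO$ be a compact neighbourhood of the polygonal line $J^0\cdots J^M$. Put $b_*=\frac12\min_{J\in\mathcal Q}\max_\theta b>0$. We first prove the following.

\smallskip
{\it There are $C_1,\kappa_0>0$ with this property. Let $\kappa\le\kappa_0$, $J\in\mathcal Q$, $b(\theta,J)\ge b_*$, and let $\xi\in\mathcal E$ be a unit vector. Then some chain of duration at most $C_1$ starts at $(\theta,J)$, ends at a point where $b\ge b_*$, and increases $\xi\cdot J$ by at least $\kappa$.}
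\smallskip

By compactness it suffices to treat the triples $(\theta,J,\xi)$ near a given one. For the given triple, take the plan of lemma \ref{plan}. We construct a chain that makes one excursion for each interval of the plan and waits during the rest of the time. Limits are taken as $\kappa\to0$ and as the triple tends to the given one.

Along waiting arcs and excursions, $\dot\theta=\sigma+o(1)$ and $\dot J=O(\kappa)$. So $z(s)$ converges to the line of the plan. The function $\kappa^{-1/2}S$ converges to $8\sqrt b$ uniformly, and in $C^1$ on compact subsets of $\{b>0\}$. Such subsets lie in $\cD$ for small $\kappa$.

At any time close to the beginning of an $\ell$-interval we therefore have $\Theta\ne0$, and lemma \ref{exc} lets us leave the waiting arc. The resulting solution preserves $\cA$. So it returns to $\{K=E\}$ when $S$ regains its initial value. This happens near the end of the interval, where again $\Theta\ne0$. In between, the frozen orbit converges, after rescaling, to the orbit that defines $\Phi_\ell$. Consequently $\dot J/\kappa$ converges boundedly to $-\partial_\theta(A_0+\Phi_\ell(b))$, if the departure time tends to the beginning of the interval. On waiting arcs it converges to $-\partial_\theta(A_0+b)$.

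Likewise, for each departure time, $\kappa^{-1/2}\cN$ converges to $\int ds/T_0$, where $T_0$ is the duration of a swing of the limit pendulum. This integral decreases strictly when the departure is delayed. Indeed, the interval of integration shrinks, and at each time the orbit lies closer to the separatrix, so that $T_0$ is larger. Hence, on any fixed small interval of departure times, $\cN$ is eventually not constant. Such an interval then contains the departure time of a twisting excursion.

We obtain chains whose change of $J$, divided by $\kappa$, is as close as we wish to $\Delta$. This proves the statement in italics.

We now concatenate such chains, starting from a point with $J=J^0$ and $b\ge b_*$. The quantities $g\cdot J$, $g\in G$, are constant. So is the value of $K=\sigma\cdot J+o(1)$ on the waiting arcs. Thus $J$ stays at distance $o(1)$ from $J^0+\mathcal E$, uniformly in time.

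We may assume $\eta$ small. Subdivide the polygonal line by points at mutual distance at most $\eta/2$, and aim at them in turn. Let $J^*$ be the current target and $D$ the orthogonal projection of $J^*-J$ on $\mathcal E$. While $|D|>\eta/2$, we append the chain given above for $\xi=D/|D|$. This lowers $|D|^2$ by at least $\eta\kappa-C\kappa^2\ge\eta\kappa/2$. So $J$ stays in $\mathcal Q$, and each target is approached within $\eta$ after $O(1/\kappa)$ steps.
\end{proof}

\section{The shadowing theorem}

The next theorem holds for any system (\ref{SF}). It does not assume that the slow dynamics is close to integrable.

\begin{theorem}\label{shad}
Let $\bar z(s)$, $0\le s\le s_f$, be a chain for $V$, and let $\eta>0$. For all small $\delta$, system (\ref{SF}) has a solution such that $|z(s)-\bar z(s)|\le\eta$ and $|h_\delta-K(\bar z(0))|\le\eta$ on $[0,s_f]$.
\end{theorem}

\begin{remark}
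The solution makes about $\cN/\delta$ swings during each excursion. The proof controls only the unstable direction of the saddle. The fast angles, which are hidden in the remainders of (\ref{SF}), never have to be adjusted. This is why neither an ergodization time nor an exponentially small quantity appears.
\end{remark}

\begin{proof}
Since $dV(X_V)=0$, the function $h_\delta$ is constant up to $o(1)$ along solutions. By an {\it arc} we mean a family of solutions that depends continuously on a parameter $\alpha$ in a compact interval.

\medskip\noindent
{\it Step 1: motion near the separatrix.}
Let $z$ vary in a compact neighbourhood in $\cD$ of the waiting arcs of $\bar z$. For small $\delta$, $h_\delta(\cdot,\cdot,z)$ has a saddle. Let $w$ be $h_\delta$ minus its value at the saddle. By the Morse lemma with parameters, there are coordinates $(u,v)$ near the saddle in which $w=uv$. In the box $\mathcal B=\{|u|,|v|\le r\}$ we have
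\begin{equation}\label{box}
\delta\dot u=\nu u+O(\delta),\qquad \delta\dot v=-\nu v+O(\delta),\qquad \dot w=O(|u|+|v|).
\end{equation}
Here $\nu$ is a function with $c\le\nu\le C$, and the constants do not depend on $r$. For small $\delta$, solutions enter $\mathcal B$ transversally through the faces $v=\pm r$ and leave it transversally through the faces $u=\pm r$.

If a solution stays in $\mathcal B$ during $[s_0,s_1]$, then (\ref{box}) gives
\begin{equation}\label{uv}
|v(s)|\le re^{-c(s-s_0)/\delta}+C\delta,\qquad |u(s)|\le re^{-c(s_1-s)/\delta}+C\delta .
\end{equation}
In particular $z$ follows the flow of $X_K$ up to $o(1)$ during such a stay.

Fix $\gamma>0$ such that $|\Theta|\ge5\gamma$ near the end points of all the excursions of $\bar z$. We then fix $r$ small, and after that $w_0\in(0,r^2)$ small. For small $\delta$ the following four statements hold.

\smallskip
(a) {\it A solution that leaves $\mathcal B$ after a stay longer than $2\sqrt\delta$ does so with $|w|\le\gamma\delta/2$.}

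By (\ref{uv}), $w=O(\delta^2)$ a time $\sqrt\delta$ before the exit. By (\ref{box}) and (\ref{uv}), it then changes by at most $C\delta(r+\sqrt\delta)$.

\smallskip
(b) {\it A solution that enters $\mathcal B$ with $\gamma\delta\le|w|\le w_0$ leaves it within a time $C\delta|\log|w||$. It leaves through the face on which $u$ has the sign that $w/v$ had at the entry. Meanwhile $w$ changes by at most $\gamma\delta/2$.}

At the entry $|u|\ge\gamma\delta/r$. For small $r$ this dominates the term $O(\delta)$ in (\ref{box}), so $|u|$ grows exponentially. The change of $w$ is at most $C\delta(r+\delta|\log\delta|)$.

\smallskip
(c) {\it A solution that leaves $\mathcal B$ with $|w|\le w_0$ enters it again after a time $O(\delta)$. Meanwhile $w$ changes by $-\delta\Theta(z)$, up to an error $\gamma\delta/2$.}

In the time $\tau=s/\delta$ the solution is close to a separatrix of the frozen pendulum, if $w_0$ and $\delta$ are small. We have
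\[
\dot w=d(V-K)(X_V)+o(1)=d(V-K)(X_K)+o(1),
\]
where the differentials are taken in $z$. The integral of $d(V-K)$ with respect to $\tau$ along either separatrix equals $-dS$. The part of the separatrix that lies in $\mathcal B$ contributes $O(r)$.

\smallskip
(d) {\it Let the members of an arc be in $\mathcal B$ at times that depend continuously on $\alpha$ and are smaller than $s'$. Suppose that the two end members then leave through opposite faces before $s'$. Then there is a subarc whose members all stay in $\mathcal B$ until $s'$, and whose end members lie on the two faces $u=\pm r$ at time $s'$.}

The sets $O_\pm$ of parameters for which the solution leaves through $u=\pm r$ before $s'$ are open and disjoint. Say that the left end lies in $O_-$ and the right end in $O_+$. Take $\alpha_2=\inf O_+$ and $\alpha_1=\sup\{\alpha\in O_-:\alpha<\alpha_2\}$. The subarc is $[\alpha_1,\alpha_2]$.

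\medskip\noindent
{\it Step 2: the induction.}
For a time $s$ in a waiting arc, let $\mathcal P(s)$ be the following statement.

\smallskip
{\it For every $\eta>0$ and all small $\delta$ there is an arc whose members satisfy the conclusion of the theorem on $[0,s]$ and lie in $\mathcal B$ at time $s$, the two end members being then on the faces $u=r$ and $u=-r$.}
\smallskip

The initial data $z=\bar z(0)$, $v=0$, $|u|\le r$ prove $\mathcal P(0)$. By (d) and (\ref{uv}), $\mathcal P(s)$ implies $\mathcal P(s')$ for every later time $s'$ in the same waiting arc. It remains to pass an excursion $[s_-,s_+]$ of $\bar z$. We assume $\mathcal P(s)$ for some earlier time $s<s_-$ of the preceding waiting arc.

\medskip\noindent
{\it Step 3: departure.}
Prolong that waiting arc slightly beyond $s_-$. Since the excursion is twisting, there are times $s_1<s_2$, as close to $s_-$ as we wish, such that the excursions leaving the waiting arc at $s_1$ and at $s_2$ have different values of $\cN$. Take the arc given by $\mathcal P(s)$, with a tolerance so small that this difference persists for nearby starting points.

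The exit time from $\mathcal B$ is continuous along the arc. It equals $s$ for the end members, and by (d) it exceeds $s_2$ for some member. So we may restrict to a subarc on which the exit time stays in $[s_1,s_2]$ and equals $s_1$ and $s_2$ at the two ends.

Let $W=\pm w$, with the sign of $-\Theta(\bar z(s_-))$. By (a) and (c), each member enters $\mathcal B$ again with $W\ge4\gamma\delta$. Call {\it cycle} a passage through $\mathcal B$ followed by a loop outside it. By (b) and (c), as long as $W\le w_0$, each cycle raises $W$ by at least $4\gamma\delta$ and lasts at most $C\delta|\log W|$. Hence $W$ reaches any small fixed value $\eta'$ after $O(\eta'/\delta)$ cycles, in a time $O(\eta'|\log\eta'|)$.

While the energy stays away from the separatrix, the averaging theorem for one fast phase \cite[Ch.~6]{AKN} applies. It shows that $z$ follows $\overline X_E$ up to $o(1)$, and that a swing lasts $\delta(T+o(1))$. Consider a sequence of members with $\delta\to0$. Any limit curve leaves $\{K=E\}$ immediately after the exit time and then solves the averaged equation. By lemma \ref{exc} it is the excursion that starts at the limit exit point. So, uniformly along the arc, each member follows the excursion issued from its own exit point. All these excursions are as close to that of $\bar z$ as we wish.

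\medskip\noindent
{\it Step 4: return.}
Near $\bar z(s_+)$ the function $\Theta$ has the opposite sign, by the formula for $\dot w$ in the proof of lemma \ref{exc}. Fix $s_m<s_+$ so close to $s_+$ that, during $[s_m,s_+]$, $\bar z$ stays in the region where $|\Theta|\ge5\gamma$ and $|K-E|<w_0/2$. This choice does not depend on $s_1,s_2$, and we make it first.

After the time $s_m$, each cycle lowers $W$ by at least $4\gamma\delta$, until the solution first enters $\mathcal B$ with $W\le\gamma\delta$. We call this entry its {\it return}. By the estimate of step 3, read backwards, the return occurs at the end of the member's excursion, up to $o(1)$.

We count the swings with a section $x=x_0(s,z)$. For a librating excursion, $x_0$ is the minimum point of $V(\cdot,z)$. For a rotating excursion we make the same choice near the two ends. In between, $Y$ stays away from $0$, and any smooth interpolation will do. All the crossings of the section are transversal. Let $N(\alpha)$ be their number between the departure and the return.

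The swings made with $W\le\eta'$ are $O(\eta'/\delta)$ in number. Hence $\delta N(\alpha)$ equals the value of $\cN$ for the corresponding excursion, up to $o(1)$. By the choice of $s_1$ and $s_2$, the values of $N$ at the two ends of the arc differ by at least $c/\delta$.

Let $N_0$ be the minimum of $N$, attained at $\alpha_0$. Choose $\alpha_1$ with $N(\alpha_1)\ge N_0+2$. If $s_1,s_2$ are close enough to $s_-$, the oscillation of $\cN$ along the arc is less than half of $\int_{s_m}^{s_+}ds/T$. The crossing of rank $N_0-1$ then occurs after $s_m$ for every member. For $j\ge N_0$, let $W_j(\alpha)$ be the value of $W$ at the entry in $\mathcal B$ that follows the $j$-th crossing.

By transversality, $W_{N_0}$ is defined and continuous on the whole arc. We have
\[
W_{N_0}(\alpha_0)\le\gamma\delta<W_{N_0}(\alpha_1).
\]
Move from $\alpha_1$ towards $\alpha_0$, and let $\alpha_2$ be the first parameter at which $W_{N_0}=\gamma\delta$. Between $\alpha_1$ and $\alpha_2$, statements (b) and (c) apply to the next cycle. So the following entry point and entry time depend continuously on $\alpha$, and
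\[
W_{N_0+1}(\alpha_1)>\gamma\delta,\qquad W_{N_0+1}(\alpha_2)\le-3\gamma\delta .
\]
By continuity, all these entries take place through the same face. By (b), the members $\alpha_1$ and $\alpha_2$ then leave $\mathcal B$ through opposite faces, within a time $o(1)$.

The entry times are as close to $s_+$, and the entry values of $z$ as close to $\bar z(s_+)$, as we wish. Now (d) and (\ref{uv}) give $\mathcal P(s')$ for every $s'>s_+$ in the next waiting arc. This completes the induction.
\end{proof}

Lemma \ref{chain} and theorem \ref{shad} together give a general diffusion theorem.

\begin{theorem}\label{gen}
Let $V_\kappa$ be as in (\ref{Vk}) and satisfy condition \ref{cond}. Let $J^0,\dots,J^M\in\cO$ satisfy $J^j-J^0\in\mathcal E$, and let $\eta>0$. There are $C,\kappa_0>0$ with the following property. For $0<\kappa\le\kappa_0$ and all small $\delta$, any system (\ref{SF}) with $V=V_\kappa$ has a solution, and times $0=s_0\le s_1\le\dots\le s_M\le C/\kappa$, such that $|J(s_j)-J^j|\le\eta$ for all $j$.
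\end{theorem}

Applying it to the planetary problem, we obtain our main result.

\begin{theorem}\label{main}
Let $n\ge2$, and let $p,q,k$ be as in (\ref{res}). For almost every $a=(a_1,\dots,a_n)$ with $(a_2/a_1)^{3/2}=p/q$, and then for almost every $m\in(0,\infty)^n$, the following holds.

Let $J^0,\dots,J^M\in[0,\infty)^{2n-1}$ have the same value of $\sum_lJ_l$ and the same value of $\sum_l\sigma_lJ_l$. Let $\eta>0$. There are $C,\rho_0>0$ and a positive function $\mu_0$ such that, for $0<\rho\le\rho_0$ and $0<\mu\le\mu_0(\rho)$, Hamiltonian (\ref{H}) has a solution, and times $0=t_0\le t_1\le\dots\le t_M=T_d$, with
\[
\big|\rho^{-2}\cI(t_j)-J^j\big|\le\eta\quad(0\le j\le M),\qquad
T_d\le\frac{C}{\mu\rho^{k-2}} .
\]
During $[0,T_d]$ the semi-major axes stay within $C\sqrt\mu$ of $a$, and the eccentricities and inclinations stay below $C\rho$.

Conversely, for all $R,\eta>0$ there is $c>0$ with the following property, for $\rho$ small and $\mu$ small depending on $\rho$. Consider any solution with vertical angular momentum, whose semi-major axes are initially within $R\sqrt\mu$ of $a$, and whose eccentricities and inclinations are initially below $R\rho$. It needs a time at least $c/(\mu\rho^{k-2})$ to change $\rho^{-2}\cI$ by $\eta$.
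\end{theorem}

\begin{proof}
Adding the same small multiple of $(1,\dots,1)$ to all the $J^j$, we may assume that they lie in $\cO=(0,\infty)^d$. Their differences lie in $\mathcal E$.

Take $a$ and $m$ as in (\ref{dio}) and lemma \ref{planet}. By lemma \ref{nf}, the motion obeys (\ref{SF}). Pass to the coordinates of lemma \ref{planet}, and replace $Y$, $\delta$, $h_\delta$ by $Y/\rho$, $\delta/\rho$, $(h_\delta-{\rm const})/\rho^2$. We obtain (\ref{SF}) with $V=V_\kappa$ and $\kappa=\rho^{k-2}$. Theorem \ref{gen} applies once $\rho$ is small and $\mu$ is small depending on $\rho$.

The changes of variables give $\rho^{-2}\cI=J+O(\rho^2)+o(1)$ as $\mu\to0$. Along the solution, $J$ stays near the polygonal line $J^0\cdots J^M$, and $Y$ is bounded since $h_\delta$ is almost constant. This bounds the eccentricities and inclinations, and gives $\Lambda-\Lambda^0=O(\sqrt\mu)$. Since $t=s/\mu$, the first part follows.

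For the converse we use (\ref{nform}), for bounded $s$. The components of $\Lambda$ transverse to $l^0$ change by $O(\mu^2)$. Since $H_0$ is strictly concave and $l^0\cdot\omega=0$, conservation of energy keeps $\Lambda-\Lambda^0=O(\sqrt\mu)$. Hence $\dot\zeta=X_V+O(\sqrt\mu)$. In the coordinates of lemma \ref{planet}, $V$ is a function of the $|\zeta_l|^2$ up to $O(|\zeta|^k)$. So $J_l=\rho^{-2}|\zeta_l|^2$ satisfies $|\dot J_l|\le C\rho^{k-2}$ as long as $J$ stays bounded, for small $\mu$. This gives the lower bound.
\end{proof}

\begin{remark}
The two constraints cannot be removed. The angular momentum equals $\sum\Lambda_j-\sum\cI_l$, up to higher order terms. The quantity $Y^2/2+V$ is conserved in the limit $\mu\to0$, and inside the resonant zone, where $Y^2=O(\rho^k)$, it equals a constant plus $\sigma\cdot\cI+O(\rho^4)$.
\end{remark}

\begin{remark}
For two planets there are two apsidal frequencies $0<\sigma_1<\sigma_2$ and one nodal frequency $\sigma_3=-\sigma_1-\sigma_2$. Theorem \ref{main} connects $J^0=(1,0,0)$, which is a coplanar state, to $J^1=(0,1-\vartheta,\vartheta)$, where
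\[
\vartheta=\frac{\sigma_2-\sigma_1}{\sigma_1+2\sigma_2}.
\]
So a fixed fraction of the angular momentum deficit passes from the eccentricities to the mutual inclination, and back again if we wish. For $n\ge3$ the theorem also holds in the plane, with $d=n$; one simply omits the nodal modes from the proof.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A1} V.I. Arnold, {\it Small denominators and problems of stability of motion in classical and celestial mechanics}, Russian Math. Surveys 18 (1963).

\bibitem{A2} V.I. Arnold, {\it Instability of dynamical systems with several degrees of freedom}, Soviet Math. Dokl. 5 (1964).

\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, {\it Mathematical aspects of classical and celestial mechanics}, 3rd ed., Springer, 2006.

\bibitem{BB} M. Berti, P. Bolle, {\it Fast Arnold diffusion in systems with three time scales}, Discrete Contin. Dyn. Syst. 8 (2002).

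\bibitem{Bo} S.V. Bolotin, {\it Local adiabatic invariants near a homoclinic set of a slow--fast Hamiltonian system}, Proc. Steklov Inst. Math. 310 (2020).

\bibitem{BG} N. Br\"annstr\"om, V. Gelfreich, {\it Drift of slow variables in slow-fast Hamiltonian systems}, Physica D 237 (2008).

\bibitem{CaG} M.J. Capi\'nski, M. Gidea, {\it Arnold diffusion in the full three-body problem}, arXiv:2504.09273.

\bibitem{CG} L. Chierchia, G. Gallavotti, {\it Drift and diffusion in phase space}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994); erratum, 68 (1998).

\bibitem{CP1} L. Chierchia, G. Pinzari, {\it The planetary $N$-body problem: symplectic foliation, reductions and invariant tori}, Invent. Math. 186 (2011).

\bibitem{CP2} L. Chierchia, G. Pinzari, {\it Planetary Birkhoff normal forms}, J. Mod. Dyn. 5 (2011).

\bibitem{CFG1} A. Clarke, J. Fejoz, M. Guardia, {\it Why are inner planets not inclined?}, Publ. Math. IH\'ES 140 (2024).

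\bibitem{CFG2} A. Clarke, J. Fejoz, M. Guardia, {\it A counterexample to the theorem of Laplace--Lagrange on the stability of semimajor axes}, arXiv:2303.05979.

\bibitem{F} J. F\'ejoz, {\it D\'emonstration du ``th\'eor\`eme d'Arnold'' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman)}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{FGKR} J. Fejoz, M. Guardia, V. Kaloshin, P. Rold\'an, {\it Kirkwood gaps and diffusion along mean motion resonances in the restricted planar three-body problem}, J. Eur. Math. Soc. 18 (2016).

\bibitem{GGM} G. Gallavotti, G. Gentile, V. Mastropietro, {\it Separatrix splitting for systems with three time scales}, Comm. Math. Phys. 202 (1999).

\bibitem{GKMR} M. Guardia, V. Kaloshin, P. Mart\'{\i}n, P. Rold\'an, {\it Stochastic behavior along mean motion resonances in the restricted planar 3-body problem}, arXiv:2603.19894.

\bibitem{GPS} M. Guardia, J. Paradela, T.M. Seara, {\it A degenerate Arnold diffusion mechanism in the restricted 3 body problem}, arXiv:2302.06973.

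\bibitem{HM} S.P. Hastings, J.B. McLeod, {\it Chaotic motion of a pendulum with oscillatory forcing}, Amer. Math. Monthly 100 (1993).

\bibitem{KK} T.J. Kaper, G. Kova\v{c}i\v{c}, {\it Multi-bump orbits homoclinic to resonance bands}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem{MD} C.D. Murray, S.F. Dermott, {\it Solar system dynamics}, Cambridge University Press, 1999.

\bibitem{N} A.I. Neishtadt, {\it On the change in the adiabatic invariant on crossing a separatrix in systems with two degrees of freedom}, J. Appl. Math. Mech. 51 (1987).

\bibitem{Ni} L. Niederman, {\it Stability over exponentially long times in the planetary problem}, Nonlinearity 9 (1996).

\bibitem{Pr} M. Procesi, {\it Exponentially small splitting and Arnold diffusion for multiple time scale systems}, Rev. Math. Phys. 15 (2003).

\bibitem{W} J. Wisdom, {\it A perturbative treatment of motion near the 3/1 commensurability}, Icarus 63 (1985).

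\end{thebibliography}

\end{document}
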